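# When is a Steinberg group an amalgam?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Allcock gave sufficient conditions for the Steinberg group of a generalized Cartan matrix $A$ over a commutative ring $R$ to equal its pre-Steinberg group. We determine exactly when this happens. As a consequence, we classify the finitely presented Steinberg and Kac–Moody groups over finite fields, over $\mathbb Z$, and over all rings with finitely generated additive group. In particular, non-2-spherical Kac–Moody groups are never finitely presented, as had been conjectured.

## 1. Introduction

Let $A$ be a generalized Cartan matrix with finite index set $I$, and let $R\ne0$ be a commutative ring. As in [A1], $\mathrm{St}_A(R)$ is the Steinberg group, and $\mathfrak G_D(R)$ is Tits' Kac–Moody group for a root datum $D$ with matrix $A$.

The pre-Steinberg group $\mathrm{PSt}_A(R)$ is defined like $\mathrm{St}_A(R)$, but with only the Chevalley relations coming from finite root subsystems. It has an explicit presentation in terms of the Dynkin diagram, and it is the direct limit of its rank 1 and rank 2 analogues [A1, Theorem 1.2, Corollary 1.3].

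### Previous results

Allcock [A1, Theorem 1.1], [A2] proved that $\mathrm{PSt}_A(R)\to\mathrm{St}_A(R)$ is an isomorphism in these cases:

- $A$ is 3-spherical, or irreducible affine of rank $>2$;
- $A$ is 2-spherical, $R$ has no quotient $\mathbb F_2$ if there is a multiple bond, and $R$ has no quotient $\mathbb F_3$ if there is a triple bond.

The second case extends a theorem of Abramenko and Mühlherr over fields [AM].

It is conjectured that a non-2-spherical Kac–Moody group over a finite field is never finitely presented. Abramenko and Gates [AG] proved this for certain families of diagrams, including all those of rank 3. Bischof [B] gave the first 2-spherical example that is not finitely presented, namely type $(4,4,4)$ over $\mathbb F_2$. See [Ma] for a recent account.

### New results

Let $X$ be a set of nodes and $x\notin X$. Say that $x$ *starts a tail off $X$* if, after deleting $X$, the component of $x$ is a path $x=q_0,q_1,\dots,q_k$ with simple bonds ($k\ge0$), and none of $q_1,\dots,q_k$ is adjacent to $X$.

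A bond $\{s,t\}$ is *tame* if either $s,t$ have no common neighbour, or they have exactly one, which is joined to both by simple bonds and starts a tail off $\{s,t\}$.

For a 2-spherical diagram, consider the following conditions.

**(T3)** Every triple bond is tame, and no two triple bonds meet.

**(T2)** All of the following hold.

- (a) Every double bond is tame.
- (b) For every triple bond with short node $s$ and long node $t$, the node $t$ starts a tail off $\{s\}$, and $s$ lies on no other multiple bond.
- (c) If $\{r,t\}$ and $\{t,s\}$ are distinct double bonds, then $t$ starts a tail off $\{r,s\}$, it is the only common neighbour of $r$ and $s$, and neither $r$ nor $s$ lies on another double bond.

Call $(A,R)$ *admissible* if $A$ is 2-spherical and (T$p$) holds for each $p\in\{2,3\}$ such that $\mathbb F_p$ is a quotient of $R$.

**Theorem.**

1. The map $\mathrm{PSt}_A(R)\to\mathrm{St}_A(R)$ is an isomorphism if and only if $(A,R)$ is admissible.
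2. If $(A,R)$ is not admissible, then neither $\mathrm{St}_A(R)$ nor $\mathfrak G_D(R)$ is finitely presented.
3. If $A$ is 2-spherical, $R$ maps onto $\mathbb F_p$ and (T$p$) fails, then $H^2(-,\mathbb F_p)$ is infinite-dimensional for both groups.

Combining this with [A1, Theorems 1.4 and 1.5] gives:

**Corollary.** If $R$ is finitely generated as an abelian group, then each of $\mathrm{St}_A(R)$ and $\mathfrak G_D(R)$ is finitely presented if and only if $(A,R)$ is admissible.

For example, among the 2-spherical hyperbolic types of rank 3, only $(3,3,4)$ is admissible over $\mathbb Z$ or $\mathbb F_2$. Over $\mathbb F_3$, the admissible ones with a triple bond are $(2,4,6)$ and $(3,3,6)$.

Section 3 proves sufficiency. Section 4 treats non-2-spherical diagrams. Sections 5 and 6 treat the remaining cases by constructing central extensions.

## 2. Notation and nested roots

Let $W$ be the Weyl group and $\Phi$ the set of real roots. For $J\subset I$, let $W_J$ and $\Phi_J$ be the standard subgroup and subsystem. We write elements of $W$ as words in the nodes, and "descent" means right descent. Put
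$$\langle\alpha,\beta\rangle=\alpha(\beta^\vee),\qquad a_{ij}=-\langle\alpha_j,\alpha_i\rangle .$$

Elements of $W$ are *chambers*. We identify a root $\alpha$ with the half-space $\{w:w^{-1}\alpha>0\}$, and write $\Phi(w)$ for the set of roots containing $w$. A root $\alpha$ *cuts* a set of chambers if both $\alpha$ and $-\alpha$ meet it.

Roots $\alpha,\beta$ *cross* if $\langle\alpha,\beta\rangle\langle\beta,\alpha\rangle\le3$. Equivalently, all four sets $\pm\alpha\cap\pm\beta$ are nonempty. The roots in their span then form a finite system, which we call a *plane*. It is conjugate to a standard rank 2 subsystem. If $\alpha,\beta$ do not cross, then they are nested when their pairings are positive, and $\alpha,-\beta$ are nested otherwise.

A pair $\varepsilon_1\subsetneq\varepsilon_0$ generates a decreasing *chain*, defined by $\varepsilon_{n+1}=-s_{\varepsilon_n}\varepsilon_{n-1}$. The chain is *hyperbolic* if $\langle\varepsilon_0,\varepsilon_1\rangle\langle\varepsilon_1,\varepsilon_0\rangle>4$. In that case $\langle\varepsilon_n,\varepsilon_0\rangle\to\infty$.

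Part (a) of the next lemma is due to Morita [Mo].

**Lemma 1.**

(a) If $\gamma\subsetneq\delta$, the only possible root $m\gamma+n\delta$ with $m,n\ge1$ is $\beta=\gamma+\delta$. If it is a root, then $\langle\gamma,\beta\rangle=\langle\delta,\beta\rangle=1$ and the structure constant is $\pm\langle\beta,\delta\rangle$. In a symmetrizable system, $\langle\beta,\delta\rangle=|\beta|^2/|\delta|^2\ge4$.

(b) If $\delta\subset\varepsilon\subset\gamma$, then $2\langle\delta,\gamma\rangle\ge\langle\delta,\varepsilon\rangle\langle\varepsilon,\gamma\rangle$.

(c) If $\varepsilon\subsetneq\gamma$, $\langle\varepsilon,\gamma\rangle>4$, and no root crosses both, then only $1\in W$ fixes both.

*Proof.* (a) We have $\gamma\subset\beta\subset\delta$, so both pairings in $2=m\langle\gamma,\beta\rangle+n\langle\delta,\beta\rangle$ are positive. This gives the first claims. Now $\gamma=s_\beta(-\delta)$, so $e_\gamma=\pm[e_\beta,e_{-\delta}]$ and $[e_\delta,e_\gamma]=\pm\langle\beta,\delta\rangle e_\beta$. The bound holds because $\beta$ and $\delta$ do not cross.

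(b) Assume $\varepsilon\ne\gamma$, and put $\nu=2\gamma^\vee-\langle\varepsilon,\gamma\rangle\varepsilon^\vee$. Then $\varepsilon(\nu)=0$ and $\gamma(\nu)\le0$. So the orbit of $\nu$ under $\langle s_\gamma,s_\varepsilon\rangle$ lies in the cone spanned by $\gamma^\vee$ and $-\varepsilon^\vee$.

Every chamber lies in a translate of $\gamma\cap-\varepsilon$ under this dihedral group. Hence every element of $W\nu$ is a nonnegative combination of positive coroots. One of minimal height is antidominant, so $-\nu$ is nonnegative on $\Phi(w)$ for some $w$. Since $s_\varepsilon\nu=\nu$, we may take $w\notin\varepsilon$. Then $w\notin\delta$, so $\delta(\nu)\ge0$.

(c) The proof of (b), applied also to $-\gamma\subsetneq-\varepsilon$, gives two points of the Tits cone that span $\mathbb R\gamma^\vee+\mathbb R\varepsilon^\vee$. The stabilizer of a generic point between them is generated by reflections in roots orthogonal to both $\gamma$ and $\varepsilon$. There are no such roots. ∎

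For a residue field $k$ of $R$, let $G$ be the Kac–Moody group over $k$ with torus $T=\operatorname{Hom}(\mathbb Z\Phi,k^*)$. It has a twin BN-pair $(B_+,B_-,N)$ with standard parabolic subgroups $P_J^\pm$. The groups $\mathrm{PSt}_A(R)$, $\mathrm{St}_A(R)$ and $\mathfrak G_D(R)$ map naturally to $G$. They also map to the corresponding group for any one component of the diagram.

## 3. Admissibility is sufficient

We refine the induction in [AM] and [A1, §11]. Call a bond *critical* if it is multiple and $R$ maps onto $\mathbb F_2$, or if it is triple and $R$ maps onto $\mathbb F_3$.

For a pair of nodes $\{s,t\}$, the positive unipotent group is generated by:

- $U_{\alpha_s}$ and $U_{\alpha_t}$, if the pair is not a critical bond;
- these two groups and $U_{s_s\alpha_t}$, except in the *exceptional case*, where the bond is triple, $s$ is short and $R$ maps onto $\mathbb F_2$.

This is [A1, Lemma 11.1], apart from the second claim for a triple bond with $s$ short. In that case the relations listed in the proof of that lemma show that the abelianization, modulo the three root groups, is $R/(2,\ x^2-x:x\in R)$. This vanishes if $R$ has no quotient $\mathbb F_2$, and the claim follows by nilpotence.

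Let $G_w\le\mathrm{PSt}_A(R)$ be generated by the root groups of $\Phi(1)\setminus\Phi(w)$. Its image in $\mathrm{St}_A(R)$ is the unipotent group of this set of roots, with unique factorization into root groups [A1, Theorem 10.1].

Call $w$ *good* if $G_w$ injects into $\mathrm{St}_A(R)$. Up to $W$, every prenilpotent pair lies in some $\Phi(1)\setminus\Phi(w)$. So it suffices to show that every $w$ is good.

Elements of standard rank 2 subgroups are good. By the Chevalley involution, goodness is preserved by inversion. Call $w$ *minimal* if it is not good and has least possible length.

**Lemma 2.** Suppose a minimal $w$ has a reduced word ending in $ts$. Then $\{s,t\}$ is a critical bond, and $w=uts$ where neither $s$ nor $t$ is a descent of $u$. Outside the exceptional case, $ust$ is also minimal.

*Proof.* Write $w=uy$, with $y\in W_{\{s,t\}}$ and $u$ shortest in its coset.

Suppose $uy'$ is good, where $y'\in W_{\{s,t\}}$. Then $U_\gamma$ normalizes $G_u$ for every $\gamma\in\Phi(u)\setminus\Phi(uy')$. Indeed, for $\alpha\in\Phi(1)\setminus\Phi(u)$, a root $m\alpha+n\gamma$ with $m\ge1$ lies outside $u\Phi_{\{s,t\}}$, and hence in $\Phi(1)\setminus\Phi(u)$.

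If the groups $U_\gamma$ obtained from all such $y'$ generate the positive unipotent group of $u\Phi_{\{s,t\}}$, then $G_w$ is the product of its root groups, so $w$ is good. By the generation statements above, this happens if the pair is not critical, or if $\ell(y)\ge3$, or if $ust$ is good and the case is not exceptional. ∎

By inversion, a reduced word for a minimal element must also begin with a critical bond.

**Lemma 3.** Let $x$ start a tail $q_0,q_1,\dots$ off $X$. If $x$ is the only descent of $v$, and $vx$ has no descent in $X$, then $v=q_k\cdots q_1q_0$ for some $k$.

*Proof.* Suppose $v=v'q_k\cdots q_0$ is reduced and $y$ is a descent of $v'$. Then $y\ne q_k$. If $y\in X$, it is a descent of $vx$. If $y=q_j$ with $j<k$, then $q_{j+1}$ is a descent of $v$. Any other $y\ne q_{k+1}$ commutes with $q_0,\dots,q_k$ and is a descent of $v$. So $y=q_{k+1}$, and we continue. ∎

Now let $(A,R)$ be admissible, and suppose $w=uts$ is minimal.

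**A triple bond, when $R$ maps onto $\mathbb F_2$.** By Lemma 2 we may assume $s$ is short. A descent $y\ne t$ of $ut$ would give another multiple bond $\{y,s\}$, contrary to (T2b). So Lemma 3 gives $w=q_k\cdots q_0s$. This has rank 2 or begins with a simple bond, a contradiction.

In the remaining cases, $uts$ and $ust$ are both minimal. Minimal elements can end only in double bonds if $R$ maps onto $\mathbb F_2$, and only in triple bonds otherwise. Call these bonds *relevant*.

We have $u\ne1$. Let $r$ be a descent of $u$. If $r$ is not adjacent to $s$, then $ust$ ends in $rt$, so $\{r,t\}$ is relevant. The same holds with $s$ and $t$ exchanged.

**No other relevant bond meets $\{s,t\}$.** Then $r$ is a common neighbour of $s$ and $t$. By tameness it is the only descent of $u$.

If $t$ were a descent of $ur$, then $w$ would end in $trts=rtrs$, hence in a simple bond. Similarly $s$ is not a descent of $ur$. By Lemma 3, $w=q_k\cdots q_0ts$ with $q_0=r$. This begins with a simple bond, a contradiction.

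**Another relevant bond meets $\{s,t\}$.** After renaming, we are in the situation of (T2c), and $r$ is the only possible descent of $u$. Write $u=vr$. By Lemma 2, the three elements
$$vrts,\qquad vrst=vsrt,\qquad vstr$$
are minimal. Since $rst$ begins with commuting letters, $v\neq1$.

Let $y$ be a descent of $v$, so $y\ne r,s$. If $y$ is adjacent to $t$, then $vrst$ ends in the simple bond $yt$. If $y\ne t$ is not adjacent to $t$, we may assume it is not adjacent to $s$. Then $vstr$ ends in $yr$, which is not a double bond. So $t$ is the only descent of $v$.

If $r$ were a descent of $vt$, then $vrts$ would end in $rtrts=trtrs$, which is impossible. The same applies to $s$. Hence $v=q_k\cdots q_0$ with $q_0=t$. So $w$ begins with a simple bond or with $trt$. Both contradict Lemma 2 for $w^{-1}$.

This proves sufficiency.

## 4. Diagrams that are not 2-spherical

Suppose $m_{st}=\infty$, and put $J=I\setminus\{s,t\}$. As in [AG] we use a product of two trees. A winding number removes the need for finite stabilizers.

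Let $\Sigma$ be the generating set consisting of the elements of the $U_{\pm\alpha_i}$, the elements $S_i^{\pm1}$ of [A1], and, for $\mathfrak G_D(R)$, the torus.

**Proposition 4.** For each $M\geq 1$ there is a word in $S_s,S_t,x_{\pm\alpha_s}(1),x_{\pm\alpha_t}(1)$ that is trivial in $\mathrm{St}_A(R)$, but is not a consequence of the words in $\Sigma$ of length $\le M$ that are trivial in $G$.

The relators of $\mathrm{PSt}_A(R)$ in [A1, Theorem 1.2] have bounded length, as do those of any finite presentation. So this proves the Theorem for non-2-spherical $A$.

*Proof.* A group with a BN-pair is the direct limit of its standard spherical parabolic subgroups of rank $\le2$ (Tits). Thus $G$ is the amalgam of $P^\pm_{J\cup s}$ and $P^\pm_{J\cup t}$ over $P_J^\pm$. Let $o_\pm$ be the base edges of the two Bass–Serre trees.

In the chain with $\varepsilon_0=\alpha_s$ and $\varepsilon_1=-\alpha_t$, take $\alpha=\varepsilon_{4n}$ with $n$ large. Then $\alpha+\alpha_s=\langle\alpha_s,\varepsilon_{2n}\rangle\varepsilon_{2n}$, where the coefficient is at least 2. So $\alpha+\alpha_s$ is not a root.

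Write $\alpha=-w\alpha_i$, where $wi$ is an alternating word in $s,t$ beginning with $t$, and $\ell(w)>M$. Let $\dot w$ be the corresponding word in $S_s,S_t$. By Lemma 1(a), the words
$$a=\dot w\,x_{-\alpha_i}(1)\,\dot w^{-1},\qquad b=x_{\alpha_s}(1)$$
commute in $\mathrm{St}_A(R)$. For each prefix $z$ of $w$, the element $a$ fixes $zo_-$ and $b$ fixes $zo_+$.

Let $H_+$ be the branch at the vertex $wP^+_{J\cup i}$ whose first edge is $e_+=awo_+$. Let $H_-$ be the branch at $P^-_{J\cup s}$ whose first edge is $e_-=bo_-$. Put $f_\pm(g)=1$ if $go_\pm\in H_\pm$, and $f_\pm(g)=0$ otherwise.

A generator moves $o_\pm$ at most to an adjacent edge. So $f_\pm$ can change along a step of a word only if one endpoint $g$ of that step satisfies $go_\pm=e_\pm$.

We have $(e_+,e_-)=ab(wo_+,o_-)$. Hence $go_+=e_+$ and $gho_-=e_-$ imply
$$h\in B_+W_Jw^{-1}W_JB_- .$$
The element $w^{-1}$ is shortest in its double coset, while a product of $m$ generators lies in some $B_+vB_-$ with $\ell(v)\le m$. Therefore, along any path of length $\le M$, one of $f_+,f_-$ is constant.

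For a word tracing the path $g_0,\dots,g_m$ in $G$, define its *area* as
$$\sum_j f_+(g_{j-1})\bigl(f_-(g_j)-f_-(g_{j-1})\bigr).$$
No step changes both functions, so area is unchanged by free cancellation. It vanishes on closed paths of length $\le M$, and hence on their consequences.

Now follow $aba^{-1}b^{-1}$ from 1. The function $f_-$ is constant along the subwords $a^{\pm1}$. So the area is $f_+(a)-f_+(b)=1$. ∎

## 5. Central extensions

From now on $A$ is 2-spherical and $k=\mathbb F_p$ is a quotient of $R$, with $p\in\{2,3\}$. We work in a component where (T$p$) fails, so we may assume the diagram is connected.

### 5.1 Closed sets of roots

Let $\Psi$ be a plane of type $B_2$ or $G_2$, and let $a$ (short) and $b$ (long) be the simple roots of $\Psi\cap\Phi(v)$. The *linked pair* of $\Psi$ at $v$ is

- $\{a+b,\ 2a+b\}$ if $p=2$;
- $\{a+b,\ 3a+b\}$ if $p=3$ and $\Psi$ has type $G_2$.

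Other planes have no linked pair. The Chevalley relations [A1, §2] show that the unipotent group of $\Psi\cap\Phi(v)$ has a homomorphism to $\mathbb F_p$ that is nonzero on exactly the two linked root groups.

A nonempty set $C\subset\Phi(v)$ is *closed at $v$* if:

- **(C1)** whenever a root of $C$ is non-simple in $\Psi\cap\Phi(v)$ for a plane $\Psi$, it belongs to the linked pair of $\Psi$, and that pair lies in $C$;
- **(C2)** whenever a root of $C$ is the sum of two nested roots in $\Phi(v)$, the structure constant is divisible by $p$.

The linked pairs make $C$ a graph, and each component of this graph is again closed.

Say that $\delta$ *touches* $\gamma$ if they cross or $\langle\delta,\gamma\rangle=\pm1$. Lemma 1(a) gives:

> $(*)$ If $C$ is closed at $v$, $C\subset\Phi(v')$, and no root separating $v$ from $v'$ touches a root of $C$, then $C$ is closed at $v'$ with the same graph.

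Say that $C$ *escapes* if there is a hyperbolic chain $(\varepsilon_n)$ such that $\varepsilon_0$ lies in every root of $C$, and $C$ is closed at some chamber of each $\varepsilon_n$. For $p=3$ we also require the graph at these chambers to be a path with two or three vertices.

**Proposition 5.** If some set escapes, then $\mathrm{PSt}_A(R)\to\mathrm{St}_A(R)$ is not injective. Moreover, $H^2(\Gamma,\mathbb F_p)$ is infinite-dimensional for $\Gamma=\mathrm{St}_A(R)$ and $\Gamma=\mathfrak G_D(R)$. In particular, these groups are not finitely presented.

### 5.2 A half-space on which $C$ is closed

The next lemma produces strongly separated walls, in the sense of Behrstock–Charney; compare [CS].

**Lemma 6.** If a root $\varepsilon$ contains a root $\varepsilon'$ with $\langle\varepsilon',\varepsilon\rangle\ge20$, then it contains a root $\eta\neq\varepsilon$ such that no root crosses both $\varepsilon$ and $\eta$.

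*Proof.* For $\zeta\subset\varepsilon'$, let $X(\zeta)$ be the set of roots crossing both $\varepsilon$ and $\zeta$. This set shrinks as $\zeta$ shrinks. Put $\zeta^*=-s_\zeta\varepsilon\subset\zeta$. Then $\langle\zeta,\varepsilon\rangle\ge10$ by Lemma 1(b), and
$$\langle\delta,\zeta^*\rangle+\langle\delta,\varepsilon\rangle=\langle\zeta,\varepsilon\rangle\langle\delta,\zeta\rangle.\tag{1}$$
Crossing roots have pairings of size at most 3, so $X(\zeta^*)\perp\zeta$.

Choose $\eta\subset\varepsilon'$ so that the span of $X(\eta)$ has least dimension. Then $X(\eta)\perp\zeta$ for all $\zeta\subset\eta$.

Let $\delta\in X(\eta)$, and let $\gamma$ be a root not orthogonal to $\delta$. Then $\gamma$ crosses every $\zeta\subset\eta$. Otherwise one of $\pm\gamma,\pm s_\zeta\gamma$ lies in $\zeta$, and so is orthogonal to $\delta=s_\zeta\delta$.

Apply this to $\gamma$ with $\zeta=\eta$, and to $s_\eta\gamma$ with $\zeta=\eta^*$. We get $\gamma\in X(\eta)$. Since the diagram is connected, $X(\eta)$ is empty or all of $\Phi$. It does not contain $\varepsilon$, so it is empty. ∎

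**Lemma 7.** If $C$ escapes, there are roots $\eta\subsetneq\varepsilon$ such that:

- $\varepsilon\subset\gamma$ and $\langle\varepsilon,\gamma\rangle\ge10$ for all $\gamma\in C$;
- no root crosses both $\varepsilon$ and $\eta$;
- $C$ is closed at every chamber of $\eta$, and no root touching $C$ cuts $\eta$.

For $p=3$ the graph is still a path with two or three vertices.

*Proof.* Passing to a subchain, assume $\langle\varepsilon_m,\varepsilon_n\rangle\ge20$ for $m>n$. Put $\varepsilon=\varepsilon_4$.

Suppose $\delta$ touches some $\gamma\in C$ and cuts $\varepsilon$. Since $|\langle\delta,\gamma\rangle|\le3$ and $\langle\varepsilon_1,\gamma\rangle\ge10$, Lemma 1(b) shows that neither of $\pm\delta$ lies in $\varepsilon_1$. So $\delta$ crosses $\varepsilon_1,\dots,\varepsilon_4$. By (1), it is orthogonal to $\varepsilon_2$ and $\varepsilon_3$, and hence to $\varepsilon$.

Let $W'$ be generated by the reflections in roots orthogonal to $\varepsilon$. It fixes $\varepsilon$, and it permutes transitively the regions cut out by these roots. Take $\eta$ from Lemma 6. None of these roots cuts $\eta$, so $\eta$ lies in one region.

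Translate $\eta$ by $W'$ into the region of a chamber of $\varepsilon$ at which $C$ is closed, and apply $(*)$. ∎

### 5.3 Proof of Proposition 5

For chambers $x,y$, let $U(x,y)\le G$ be generated by the root groups of $\Phi(x)\setminus\Phi(y)$. It is presented by these root groups and their Chevalley relations.

**Step 1: an invariant bilinear form.** Take $\eta,\varepsilon$ from Lemma 7, and replace $C$ by a component of its graph.

Choose a linear form $\chi$ on $\bigoplus_\gamma U_\gamma(k)$ with support $C$, matching the rank 2 homomorphisms on linked pairs. For $p=3$, choose the signs successively along the path. By closedness, $\chi$ defines a homomorphism on $U(x,y)$ whenever $x\in\eta$.

Choose $\beta\in C$. For $p=3$, take the middle vertex if there are three, and the short root if there are two. Choose $n\ge1$ such that $(s_\eta s_\beta)^n$ acts trivially on the coroot lattice modulo 2. Put
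$$\zeta=(s_\eta s_\beta)^n\beta,\qquad \eta'=-s_\zeta\eta,\qquad C'=-s_\zeta C,\qquad \alpha=-s_\zeta\beta .$$
Then $\delta\subsetneq\eta'\subsetneq\zeta\subsetneq\eta\subsetneq\varepsilon\subsetneq\gamma$ for all $\delta\in C'$ and $\gamma\in C$.

Transport $\chi$ by a lift of $s_\zeta$ and the Chevalley involution. This gives a form $\psi$ with support $C'$, which is a homomorphism on $U(x,y)$ whenever $y\notin\eta'$.

The form $\chi\otimes\psi$ defines a bi-additive map on *every* $U(x,y)$. Indeed, if $\Phi(x)\setminus\Phi(y)$ misses $C$ or $C'$, it is zero. Otherwise $x\in\eta$ and $y\notin\eta'$.

The form is also $T$-invariant. For $p=2$ the torus is trivial. For $p=3$, all roots of $C\cup C'$ are congruent modulo 2, because $\langle\beta,\zeta\rangle$ is even.

Distinct $N$-translates of $\chi\otimes\psi$ have disjoint supports. To see this, suppose $(\gamma,\delta)$ lies in both $C\times C'$ and $wC\times wC'$. At a chamber of $\delta$, both $C$ and $wC$ are closed, connected and contain $\gamma$. So $wC=C$, and symmetrically $wC'=C'$. For $p=2$ the two forms therefore agree. For $p=3$, the element $w$ fixes $\beta$ and $\alpha$, so $w=1$ by Lemma 1(c).

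Let $F$ be the sum of the distinct translates. It defines compatible, $N$-equivariant, bi-additive maps on all the groups $U(x,y)$. A pair $(\gamma,\delta)$ in its support has $\delta\subsetneq\gamma$, with at least $n$ roots in between. In particular,
$$F(x_\beta(1),x_\alpha(1))\ne0=F(x_\alpha(1),x_\beta(1)).\tag{2}$$
Since $\alpha+\beta$ is an even multiple of $\zeta$, the elements $x_\alpha(1)$ and $x_\beta(1)$ commute in $\mathrm{St}_A(R)$.

**Step 2: a cohomology class of $G$.** Now let $x,y$ denote cosets of finite standard subgroups of $W$. Call $(x,y)$ *generic* if no root cuts both. We claim:

> $(**)$ If $(x,y)$ is not generic, then $F$ vanishes on $U(x_0,y_0)$ for all $x_0\in x$ and $y_0\in y$.

Otherwise, after translating, $x_0\in\eta'$ and $y_0\notin\gamma$ for some $\gamma\in C$. Two distinct nested roots cannot both cut a finite coset. So $x\subset\eta$ and $y\subset-\varepsilon$. A root cutting both $x$ and $y$ then crosses $\eta$ and $\varepsilon$, a contradiction.

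Let $X_\pm$ be the posets of spherical residues of the two buildings of $G$. They are contractible [D]. A coset $x$ gives *standard* residues $x_\pm$. We use two facts [R, Chapter 6].

- Every element of $X_+\times X_-$ is $G$-equivalent to a standard pair $(x_+,y_-)$, and this pair is unique up to $W$.
- By the Levi decomposition, the stabilizer of a generic pair is $T\ltimes U(x,y)$. Here $U(x,y)=U(x_0,y_0)$, for $x_0\in x$ and $y_0\in y$ at maximal distance.

Let $\mathcal C$ be the category whose objects are the pairs $(x,y)$, and whose morphisms $(x',y')\to(x,y)$ are the $g\in G$ carrying $(x'_+,y'_-)$ into $(x_+,y_-)$. Its nerve is a model for the homotopy orbit space of $X_+\times X_-$. So the functor $\mathcal C\to G$ induces an isomorphism on cohomology.

If the target of a morphism $g$ is generic, then so is the source. In that case $g$ factors uniquely as $un$, where $u\in U(x,y)$, and $n\in N$ carries $(x',y')$ into $(x,y)$.

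Indeed, the Bruhat decompositions of the two Levi factors show that every pair inside $(x_+,y_-)$ is $U(x,y)$-equivalent to a standard pair. That standard pair is unique, because $U(x,y)$ preserves Weyl distances from $(x_0)_+$ and $(y_0)_-$. The two facts above now give the factorization.

For composable morphisms $g_1=u_1n_1$ and $g_2=u_2n_2$, with the target of $g_1$ generic, put
$$c(g_1,g_2)=F(u_1,\ n_1u_2n_1^{-1}).$$
Put $c(g_1,g_2)=0$ if that target is not generic.

We check the cocycle identity on a triple $g_1,g_2,g_3$. If the final target is generic, the identity reads
$$F(v_2,v_3)-F(v_1v_2,v_3)+F(v_1,v_2v_3)-F(v_1,v_2)=0$$
for certain $v_i\in U(x,y)$. This holds by bi-additivity. If the final target is not generic, three terms vanish by definition, and $c(g_2,g_3)$ vanishes by $(**)$.

So $c$ determines a central extension $\hat G$ of $G$ by $\mathbb F_p$. Its restriction to each $U(x,y)$ has cocycle $F$. By (2), lifts of $x_\alpha(1)$ and $x_\beta(1)$ to $\hat G$ do not commute.

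**Step 3: conclusions.** The cocycle $c$ vanishes on the full subcategory with objects $(W_J,W_J)$, $|J|\le2$. So on this subcategory the functor to $G$ lifts to $\hat G$.

This lifts the standard Levi subgroups of rank $\le2$. The lifts are compatible, since the morphisms given by $1\in G$ lift to central elements. By [A1, Corollary 1.3], the map $\mathrm{PSt}_A(R)\to G$ lifts to $\hat G$. Therefore $x_\alpha(1)$ and $x_\beta(1)$ do not commute in $\mathrm{PSt}_A(R)$, although they commute in $\mathrm{St}_A(R)$.

Finally, let $n$ run through a rapidly increasing sequence. Each commuting pair $x_\alpha(1),x_\beta(1)$ in $\Gamma$ gives a linear functional on $H^2(\Gamma,\mathbb F_p)$, namely the commutator of lifts. This functional is nonzero on the class constructed for that pair. It vanishes on all later classes, because the pairs in their supports have more roots in between. So the classes are linearly independent. ∎

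## 6. Escaping sets

It remains to show that some set escapes whenever (T$p$) fails.

### 6.1 Tools

Consider a gallery starting at $v$. Its $n$-th *wall* $\delta_n$ is the root entered at step $n$. For a root $\gamma$, call $\langle\gamma,\delta_n\rangle$ the *values* and $\langle\delta_n,\gamma\rangle$ the *dual values*.

Values are computed by Mozes' numbers game. The initial *state* is $\lambda_j=-\langle\gamma,v\alpha_j\rangle$. A step of type $x$ has value $\lambda_x$. It adds $a_{jx}\lambda_x$ to each $\lambda_j$ with $j\ne x$, and then negates $\lambda_x$.

Dual values obey the transposed rule. Estimates below that do not use the direction of the bonds hold for both kinds of values. Values *from a wall* are the later values obtained by taking $\gamma$ to be that wall.

Write $\delta\preceq\gamma$ if $\delta\subset\gamma$ and $\langle\delta,\gamma\rangle\ge2$. This relation is transitive by Lemma 1(b). A wall entered from inside $\gamma$ is $\preceq\gamma$ if both its values are at least 2, or if its dual value is at least 4.

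Call a wall *safe* if it is $\preceq$ every root of $C$. By $(*)$, crossing safe walls preserves closedness and the graph.

A *walk* is a word that goes from *stop* to stop by moves of two kinds:

- $x\to y$, where $y$ is adjacent to $x$;
- $x\to Y\to x$, where $Y$ is a set of pairwise nonadjacent neighbours of $x$, taken in any order, and $n(Y)=\sum_{y\in Y}a_{xy}a_{yx}\ge2$.

A move may not begin with the node, or a member of the set, that immediately precedes the current stop.

**Lemma 8.** Suppose a stop $x$ of a walk has value $c>0$. Suppose that before this step the state is nonnegative at the first node or nodes of the next move, and that after it the state is nonnegative away from $x$. Then the same holds at every later stop, and all later values are at least $c$. A move through $Y$ multiplies the value by at least $n(Y)-1$.

*Proof.* For $x\to y$, the new value is $c'\ge a_{yx}c$, and the state at $x$ becomes $-c+a_{xy}c'\ge0$.

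For $x\to Y\to x$, the values are $c_y\ge a_{yx}c$ and
$$c'=-c+\sum_y a_{xy}c_y\ge(n(Y)-1)c .$$
The state at $y$ becomes $-c_y+a_{yx}c'$. If $|Y|>1$, this is nonnegative because $c'\ge c_y$. If $Y=\{y\}$, it equals $(n(Y)-1)c_y-a_{yx}c\ge0$.

In both cases all other coordinates only increase. ∎

The lemma applies in particular to values from a wall $x_0$, when the walk begins with a move $x_0\to x_1$ along a multiple bond.

A *track* is a walk $x_0\cdots x_m$ with two properties:

- its first and last moves are of the first kind, along multiple bonds;
- the two pairings of its first and last walls have product greater than 4.

By Lemma 8, the second property holds if the penultimate wall does not cross the first.

The *unfolding* of a track is the word $x_0\cdots x_mx_{m-1}\cdots x_0x_1\cdots$. It is a walk from $x_1$ onwards, and its turning walls form a hyperbolic chain. So **$C$ escapes if it is closed at $v$, and some gallery from $v$ with only safe walls eventually follows the unfolding of a track.** For $p=3$ we use only Cases 1 and 5 below, where the graph has the required form.

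**Lemma 9.** Let $C$ be closed at $v$. Consider a gallery from $v$ that runs round a cycle of $n\ge3$ distinct nodes containing a multiple bond. If its first $n-1$ walls are safe, then $C$ escapes.

*Proof.* From any wall, the next $n-2$ values are at least 1, and the following one is at least 2. So all walls are safe, by transitivity.

Let $x_0x_1$ be the multiple bond, and switch to the unfolding of the track $x_0x_1\cdots x_{n-1}x_0x_1$. By Lemma 8, its walls from $x_{n-1}$ onwards are $\preceq$ its first wall. ∎

Suppose $x$ does not start a tail off $X$. Following the would-be tail, we find an induced path $x=q_0,\dots,q_k$ with simple bonds, where $q_1,\dots,q_k$ are not adjacent to $X$. We also find one of the following:

- (i) a node $y$ adjacent to $q_k$ and to $X$;
- (ii) a node $y$ joined to $q_k$ by a multiple bond;
- (iii) nonadjacent nodes $y,y'$ joined to $q_k$ by simple bonds;
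- (iv) adjacent nodes $y,y'$ joined to $q_k$ by simple bonds.

Here $y,y'$ are new nodes outside $X$, not adjacent to $q_0,\dots,q_{k-1}$. In (ii)–(iv) they are not adjacent to $X$, and we have a walk
$$L=q_0\cdots q_k\,y\,q_k\cdots q_0\qquad\text{or}\qquad L=q_0\cdots q_k\,yy'\,q_k\cdots q_0 .$$

Two remarks help in checking closedness. First, if $C\subset\Phi_K$ and $v\in W_K$, then only roots of $\Phi_K$ matter in (C1) and (C2).

Second, suppose $\gamma$ is non-simple in $\Psi\cap\Phi(v)$. Then any gallery from the wall of $\gamma$ to $v$ crosses another wall of $\Psi$. So it suffices to examine the walls of one such gallery that cross $\gamma$. We call this the *gallery test*.

### 6.2 The infinite families

**Case 1. A bond $\{s,t\}$ is not tame; it is double with $p=2$, or triple with $p=3$.**

The set $C=\{s_t\alpha_s,s_s\alpha_t\}$ is closed at 1. For both of its roots, a first step at a common neighbour $r$ has values at least 2 and leaves the state nonnegative away from $r$.

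Suppose a common neighbour $r$ does not start a tail off $\{s,t\}$. By Lemma 8, any walk from $r$ whose first move avoids $s,t$ has only safe walls. In (i), say with $y$ adjacent to $s$, use the cycle $q_0,\dots,q_k,y,s,t$. Otherwise use the unfolding of the track $stLts$, omitting the first two letters.

In the remaining cases, after possibly exchanging $s$ and $t$, there is a set $Y$ of one or two nonadjacent common neighbours with $n(Y)\ge2$ at $t$. Use the track $stYts$, again omitting the first two letters.

The values on $Y$ and at the following $t$ are at least 2, and Lemma 8 applies at that $t$. For $s_t\alpha_s$ this is because it is the first wall of the track, and the value at $t$ is at least $a_{ts}+1$. For $s_s\alpha_t$ it is because the initial state at $t$ is nonnegative.

**Case 2. $p=2$, and $\{s,t\}$ is a triple bond whose long node $t$ does not start a tail off $\{s\}$.**

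Let $J=\{s,t,\dots,x\}$ be an induced path whose other bonds are simple, allowing $x=t$. Put $J_0=J\setminus\{x\}$. Let $C_J$ be the set of short positive roots of $\Phi_J$ with full support.

Then $C_J$ is closed at 1. Indeed, a plane containing a non-simple short root has type $G_2$, linked roots have equal support, and (C2) is vacuous. The set $C_J$ is also $W_{J_0}$-invariant. Its coroots have all coefficients at least 1, and coefficient at least 3 at $x$. This gives:

> $(\dagger)$ Let $\xi$ be a root outside the span of $\Phi_J$, with $\langle\xi,\alpha_j\rangle\le0$ for all $j\in J$, strictly for $j=x$ and for some $j\in J_0$. Let $\theta$ be a positive root involving $\xi$ in the system with simple roots $\xi$ and $\alpha_j$ ($j\in J_0$). Then $\langle-\theta,\gamma\rangle\ge4$ for all $\gamma\in C_J$.

To prove this, use $W_{J_0}$ to arrange that $\langle\theta,\alpha_j\rangle\le0$ for all $j\in J_0$. We have $\langle\theta,\alpha_x\rangle\le-1$. If $\theta$ involves the neighbour of $x$ in $J_0$, then $\langle\theta,\alpha_x\rangle\le-2$. Otherwise its support is a proper part of a connected diagram, so $\langle\theta,\alpha_j\rangle<0$ for some $j\in J_0$. Either way $(\dagger)$ follows.

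In the first three subcases we start at chamber 1 with $C=C_J$.

*Subcase (i).* Take $x=q_k$ and $\xi=\alpha_y$. Apply $(\dagger)$ and Lemma 9 to the cycle $y,s,q_0,\dots,q_k$.

*Subcase (iv).* Take $x=y$ and $\xi=\alpha_{y'}$. Follow the unfolding of the track $sLs$, starting at $y'$.

The initial word $y'q_k\cdots tst\cdots q_ky'$ admits no braid move, so all its walls involve $\xi$. They are safe by $(\dagger)$. The next wall has values at least 2 from the $s$-wall, and Lemma 8 handles the rest.

*Subcase (ii) with a triple bond.* Take $x=q_k$ and $\xi=s_y\alpha_x$. Follow the unfolding of $sLs$, starting at $y$.

The first wall has dual value at least 3 and product of values at least 9, so it is safe. The walls of $x\cdots tst\cdots x$ are safe by $(\dagger)$. From the $s$-wall, the next $y$ again has dual value at least 3 and product at least 9. The following $x$ has values at least 2, and Lemma 8 handles the rest.

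*Subcase (ii) with a double bond, or (iii).* The nodes of $L$ form a diagram $K'$ of type $B_n$, $C_n$ or $D_n$. Use standard coordinates, with $\alpha_{q_i}=e_{i+1}-e_{i+2}$. Put $K=K'\cup\{s\}$ and
$$\alpha_s=\mu-e_1,\qquad \mu\perp e_i,\qquad(\mu,\mu)=-\tfrac13 .$$
Write the roots of $\Phi_K$ as $h\mu+z$, with $z\in\mathbb Z^n$.

For a sign vector $\tau$, put $\phi_\tau=h+\sum\tau_iz_i$. Each $\phi_\tau$ is $W_{K'}$-conjugate to one that is nonnegative on all simple roots. So $\phi_\tau\ge0$ on every root with $h>0$. Define
$$C=\Bigl\{h\mu+z\in W_K\alpha_s:\ h=\sum|z_i|,\ z_1<0\Bigr\}.$$
Let $v$ be the product of the letters of $L$. Its inversions are the roots of $\Phi_{K'}$ with $z_1>0$.

We show that $C$ is closed at $v$. Condition (C2) is vacuous, since the roots of $C$ have minimal length. If $\gamma\in C$ is non-simple in a plane, then the plane has type $G_2$ and $\gamma\in\{a+b,2a+b\}$, with $h(a)>0$.

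If $h(b)>0$, the same functionals $\phi_\tau$ vanish on $a+b$ and on $2a+b$. So both lie in $C$.

If $h(b)=0$, then $b=\pm e_i\pm e_j$ and $(\gamma,b)\in\{0,1\}$. The two summands of this inner product are integers, so they do not have the same strict sign. Hence we can choose $\tau$ with $\phi_\tau(\gamma)=\phi_\tau(b)=0$. Then $\tau_1=1$ and $\phi_\tau(a)=0$, so $z_1(a)\le0$. Also $z_1(b)\le0$, since $b\in\Phi(v)$. Again both linked roots lie in $C$.

From $v$, follow the unfolding of $sLs$. The first wall is $-(\mu+e_1)$, with dual value $h-3z_1\ge4$. The walls of the next $L$ are negative integer multiples of $3\mu+2e_1\pm e_i$ or $3\mu+2e_1$. Their dual values are at least 9.

From the first wall, the next $s$ has both values equal to 4, so $sLs$ is a track. The following $t$ has values at least 3, and Lemma 8 handles the rest.

**Case 3. $p=2$, the bonds $\{r,t\}$ and $\{t,s\}$ are double, $r$ is not adjacent to $s$, and one of the first two clauses of (T2c) fails.**

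Put $J=\{r,t,s\}$, and write $\gamma_i$ for the coefficient of $\alpha_i$ in $\gamma$. The positive roots of $\Phi_J$ with full support form a closed set at 1. Indeed, linked roots have equal support, and the only constants in (C2) are $\pm4$.

By the gallery test, the three roots $s_rs_t\alpha_s$, $s_rs_s\alpha_t$ and $s_ss_t\alpha_r$ form a component. Let $E$ be the set that remains after removing them. It is closed at 1.

Equivalently, $E$ consists of the positive roots of $\Phi_J$ outside the $W_{\{r,s\}}$-orbits of $\alpha_r,\alpha_s,\alpha_t,s_t\alpha_r,s_t\alpha_s$. So $E$ is $W_{\{r,s\}}$-invariant.

Every $\gamma\in E$ has $\gamma_t\ge2$. If $\gamma_t=1$, we could arrange $2\gamma_r\le a_{rt}$ and $2\gamma_s\le a_{st}$, which forces $\gamma$ to be the null root. The same bound holds for coroots.

Take $C=E$.

- If $r,s$ have another common neighbour $y$, use the cycle $y,r,t,s$. Its first three values are at least $\gamma_r+\gamma_s$, $(s_r\gamma)_r+\gamma_s$ and $2\gamma_s$. So Lemma 9 applies.

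- Suppose $t$ fails to start a tail off $\{r,s\}$ as in (i), say with $y$ adjacent to $r$. Use the cycle $q_1,\dots,q_k,y,r,t$. The values at the $q_i$ are at least $\gamma_t$. Those at $y$ and $r$ are at least $\gamma_t+\gamma_r$ and $(s_r\gamma)_r+\gamma_t$. So Lemma 9 applies.

- In (ii)–(iv), unfold the walk $sL\{r,s\}Ls$, omitting the first two letters. It is a track, since the middle move at least triples the values. Inside the first $L$ the values are at least $\gamma_t$. At its final $t$ the value is at least $a_{tr}\gamma_r+a_{ts}\gamma_s$. At the following $r$ and $s$ the values are then at least $\gamma_t$. From that $t$-wall, the next $t$ has values 2, and Lemma 8 applies there.

### 6.3 Three path diagrams

In the remaining cases we work in an induced path $K$, which is symmetrizable. In each case, every ratio $\ge4$ of squared root lengths in $\Phi_K$ is divisible by $p$. So (C2) is automatic, and it suffices that each wall be contained in every root of $C$.

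We rescale all roots to the same length, so that $a_{ij}=a_{ji}$ equals $\sqrt2$ or $\sqrt3$ on bonds. The required containment then says that the value is at least 2. Lemma 8 is unchanged.

**Case 4. $p=2$, and $y,r,t,s$ is a path of three double bonds.**

Let $E$ be as in Case 3. The root $\alpha_y$ crosses $\gamma\in E$ exactly when $\gamma_r<\sqrt2$.

In the Euclidean tiling for $\{r,t,s\}$, the coefficient $\gamma_r$ measures the distance from the wall of $\gamma$ to the vertex fixed by $W_{\{t,s\}}$. The only roots with $0<\gamma_r<\sqrt2$ are the four in $W_{\{t,s\}}\alpha_r$. Of these, only
$$\gamma'=s_ts_ss_t\alpha_r=\alpha_r+2\sqrt2\,\alpha_t+2\alpha_s$$
lies in $E$.

At the chamber $s_y$, the root $\gamma'$ is linked to $\gamma''=s_ts_ss_ts_r\alpha_y$, in the plane spanned by $\gamma'$ and $\alpha_y$. The values from $\gamma''$ along $rtsty$ are $\sqrt2,2,2\sqrt2,2,0$. The first and last of these walls lie in that plane. So $C=E\cup\{\gamma''\}$ is closed at $s_y$.

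Continue along the unfolding of the track $yrts$. At $r,t$ the values are $4,3\sqrt2$ for $\gamma'$, and $3\sqrt2,4$ for $\gamma''$. Lemma 8 applies to both roots at $t$.

Every other $\gamma\in C$ contains the initial $y$-wall and has value $\sqrt2\gamma_t\ge2$ at $r$. From the $y$-wall, the value at $t$ is 2. So all later walls lie in the $y$-wall, by Lemma 8.

**Case 5. $e,o,e'$ is a path of two triple bonds, and either $p=3$, or $p=2$ and $o$ is short in both bonds.**

Let $C$ consist of $\beta=s_es_{e'}\alpha_o$ and its linked partners in the planes $s_{e'}\Phi_{\{o,e\}}$ and $s_e\Phi_{\{o,e'\}}$. We follow the gallery $oee'\,oee'\cdots$ from 1. Up to exchanging $e$ and $e'$, the data are:

| root | coefficients at $e,o,e'$ | first values, at $o,e,e'$ |
|---|---|---|
| $\beta$ | $\sqrt3,\ 1,\ \sqrt3$ | $4,\ 3\sqrt3,\ 3\sqrt3$ |
| partner for $p=3$ | $1,\ \sqrt3,\ 3$ | $2\sqrt3,\ 7,\ 3$ |
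| partner for $p=2$ | $\sqrt3,\ 2,\ 2\sqrt3$ | $5,\ 5\sqrt3,\ 3\sqrt3$ |

The root $\alpha_{e'}$ does not cross the displayed partners, so $C$ is closed at 1 by the gallery test.

From any $o$-wall, the next $o$-wall has value 4, and the two walls after it have value $3\sqrt3$. So the $o$-walls form a hyperbolic chain, and all walls after the first three lie in the first. Thus $C$ escapes.

**Case 6. $p=2$, and $t,s,r$ is a path in which $\{s,r\}$ is double and $\{t,s\}$ is triple with $s$ short.**

In coordinates $(t,s,r)$, let $C$ consist of
$$\beta_0=s_rs_ss_ts_s\alpha_r=(\sqrt6,\,3\sqrt2,\,5),\qquad \beta_1=s_rs_ss_rs_t\alpha_s=(\sqrt3,\,4,\,3\sqrt2),$$
$$\beta_2=s_s\beta_1=\beta_1+\alpha_s,\qquad \beta_3=s_s\beta_0=\beta_0+2\sqrt2\,\alpha_s .$$

The gallery test for these four roots uses two sequences of values:

- from an $r$-wall along $stsrs$: $\sqrt2,\ \sqrt6,\ 2\sqrt2,\ 4,\ 2\sqrt2$;
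- from an $s$-wall along $trsrs$: $\sqrt3,\ \sqrt2,\ 3,\ 2\sqrt2,\ 1$.

The values below 2 give just three planes: $\Psi=s_rs_ss_t\Phi_{\{r,s\}}$, $s_rs_ss_r\Phi_{\{s,t\}}$ and $s_s\Psi$. Their linked pairs are $\{\beta_0,\beta_1\}$, $\{\beta_1,\beta_2\}$ and $\{\beta_2,\beta_3\}$ respectively. So $C$ is closed at 1.

Follow the gallery $t\,str\,str\cdots$. The first four values are:

| root | $t$ | $s$ | $t$ | $r$ |
|---|---|---|---|---|
| $\beta_0$ | $\sqrt6$ | $5\sqrt2$ | $4\sqrt6$ | $6$ |
| $\beta_1$ | $2\sqrt3$ | $7$ | $5\sqrt3$ | $5\sqrt2$ |
| $\alpha_s$ | $\sqrt3$ | $1$ | $0$ | $2\sqrt2$ |

By linearity, these values are at least 2 for every root of $C$. From any $s$-wall, the next $s$-wall has value 3, and the two walls after it have values $2\sqrt3$ and $2\sqrt2$. So $C$ escapes, as in Case 5.

### 6.4 Completion of the proof

Suppose (T3) fails. Then either some triple bond is not tame (Case 1), or two triple bonds form an induced path (Case 5).

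Suppose (T2) fails.

- A failure of (a) is Case 1.
- A failure of the first clause of (b) is Case 2.
- Suppose that clause holds for all triple bonds, but the short node $s$ of a triple bond $\{s,t\}$ lies on another multiple bond $\{s,r\}$. Then $r$ is not adjacent to $t$, and $s$ is not the long node of a triple bond. This is Case 5 or Case 6.
- Suppose (a) holds and (c) fails. Then $r$ and $s$ are not adjacent. Either Case 3 applies, or there is an induced path of three double bonds, which is Case 4.

So some set escapes whenever (T$p$) fails. Together with Section 3 and Propositions 4 and 5, this proves the Theorem. ∎
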